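\documentclass[reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\bm}{\overline{\mathsf{m}}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\newcommand{\tCont}{\widetilde{\Cont_0}}
\renewcommand{\theenumi}{\roman{enumi}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[$\ell$-adic non-linear Maslov indices]{$\ell$-adic non-linear Maslov indices and unboundedness of the group of contactomorphisms of almost all lens spaces}
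\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By measuring circle-equivariant cohomology with an $\ell$-adic valuation we construct one-parameter families of non-linear Maslov indices on lens spaces, and we show that their values on loops are affine in the parameter. We deduce that if the deck group contains a non-scalar element of age less than one, then the identity component of the contactomorphism group (the group itself, rather than its universal cover) has a continuum of independent quasimorphisms, and its discriminant, oscillation and Fraser--Polterovich--Rosen norms are stably unbounded. This covers every three-dimensional lens space $L(k,q)$ with $q\not\equiv\pm1 \pmod k$, and almost all lens spaces in each higher dimension. The same conclusions hold for the lens spaces $L_k^{2n-1}$ with equal weights and $k\geq n\geq3$.
\end{abstract}

\maketitle

\section{Introduction}

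Fix integers $n,k\geq2$ and positive integers $\underline w=(w_1,\dots,w_n)$ prime to $k$. The diagonal matrix with entries $e^{2\pi i w_j/k}$ generates a cyclic group $G\subset U(n)$ acting freely on the unit sphere of $\C^n$, and the quotient is the lens space $L=L_k^{2n-1}(\underline w)$. The form $\frac1{2\pi}\sum_j(x_jdy_j-y_jdx_j)$ induces a contact form $\alpha_0$ on $L$, whose Reeb flow $r_t$ is multiplication by $e^{2\pi it}$. We write $\Cont_0(L)$ for the identity component of the contactomorphism group of $\ker\alpha_0$, $\tCont(L)$ for its universal cover, and $\leq$ for the Eliashberg--Polterovich order \cite{EP} on the latter. Contact Hamiltonians are taken with respect to $\alpha_0$.

Several norms are defined on $\tCont(L)$. A discriminant point of a contactomorphism is a fixed point at which $\alpha_0$ is preserved, and an isotopy $\{\phi_t\}$ is called embedded if $\phi_t\phi_{t'}^{-1}$ has no discriminant point for $t\neq t'$. The discriminant norm $\nu_{\rm dis}$ of Colin and Sandon \cite{CS} is the word norm with respect to embedded isotopies. Their oscillation norm is $\nu_{\rm osc}=N_++N_-$, where $N_+$ (respectively $N_-$) is the least number of non-negative (respectively non-positive) factors in a factorization into embedded isotopies of these two kinds. The norm $\nu_{\rm FPR}(\phi)$ of Fraser, Polterovich and Rosen \cite{FPR} is the least integer $N\geq0$ with $r_{-NT}\leq\phi\leq r_{NT}$, where $T$ is the period of the Reeb flow. These three norms are invariant by conjugation. The Shelukhin--Hofer pseudonorm $\nu_{\rm SH}$ \cite{She}, the infimum of $\int_0^1\max|h_t|\,dt$ over all generating Hamiltonians, is not. Each of the four induces a norm on $\Cont_0(L)$, denoted by the same symbol, by taking the infimum over lifts.

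On the universal cover all these norms are unbounded, because of Givental's non-linear Maslov index \cite{Giv,GKPS,CS}. This unboundedness is detected on the Reeb flow, which is periodic, so it says nothing about $\Cont_0(L)$. For the sphere every conjugation invariant norm on $\Cont_0$ is bounded \cite{FPR}. Fraser, Polterovich and Rosen asked whether their norm is unbounded for real projective spaces, and whether boundedness might hold for all contact three-manifolds. Allais, Arlove and Sandon \cite{AAS} extracted from the non-linear Maslov index a spectral pseudonorm on $\tCont(L)$, and found that it induces a bounded norm on $\Cont_0(L)$. They asked whether it is equivalent to $\nu_{\rm osc}$, and whether the difference of the order selectors
$$
c_+(\phi)=\inf\{t\mid\phi\leq r_t\},\qquad c_-(\phi)=\sup\{t\mid r_t\leq\phi\}
$$
of \cite{AA} is bounded \cite[Section 5 and Remark 5.4]{AAS}. Recently Arlove and Cant \cite{AC} constructed unbounded conjugation invariant norms on $\Cont_0$ for prequantizations of certain closed symplectically aspherical manifolds. These examples are hypertight and have infinite fundamental group, and it is suggested in \cite[footnote 8]{AC} that the failure of hypertightness may prevent such norms from existing on lens spaces.

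We prove that most lens spaces do have such norms, and even quasimorphisms. Recall that a real function $q$ on a group is a homogeneous quasimorphism if $q(\phi^j)=jq(\phi)$ for $j\in\Z$ and its defect $\sup|q(\phi\psi)-q(\phi)-q(\psi)|$ is finite. The age of a unitary matrix with eigenvalues $e^{2\pi it_j}$, $0\leq t_j<1$, is $\sum_jt_j$.

\begin{thm}[Quasimorphisms on the group of contactomorphisms]\label{thm:main}
Assume that one of the following conditions holds:
\begin{itemize}
\item[(a)] $G$ contains a non-scalar matrix of age less than $1$;
\item[(b)] the weights are equal, $n\geq3$, and either $k\geq n$ or $k$ is even and at least $4$.
\end{itemize}
Then there are homogeneous quasimorphisms $q_\lambda:\Cont_0(L)\to\R$, $\lambda\in(0,1)$, a homomorphism $\Theta:C_c^\infty(0,1)\to\Cont_0(L)$ and a constant $C$ with the following properties:
\begin{enumerate}
\item \emph{Independence}: $q_\lambda(\Theta(f))=f(\lambda)$.
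\item \emph{Uniform defect}: every $q_\lambda$ has defect at most $C$.
\item \emph{Relation with norms}: $|q_\lambda|\leq C\nu$ for $\nu=\nu_{\rm dis},\nu_{\rm osc},\nu_{\rm FPR},\nu_{\rm SH}$.
\item \emph{Hamiltonians}: $\Theta(f)$ is the time-one map of an autonomous Hamiltonian $h$ with $\max|h|\leq\max|f|$.
\end{enumerate}
\end{thm}

In particular both questions of \cite{AAS} have a negative answer for these lens spaces.

\begin{cor}[Unboundedness]\label{cor:unbounded}
Under (a) or (b), the four norms are stably unbounded on $\Cont_0(L)$, this group is not uniformly perfect, and $\Theta$ is a quasi-isometric embedding of $(C_c^\infty(0,1),\max|\cdot|)$ for $\nu_{\rm FPR}$ and $\nu_{\rm SH}$. The spectral pseudonorm of \cite{AAS} is not equivalent to $\nu_{\rm osc}$, and $c_+-c_-$ is unbounded, even after minimizing over the lifts of each contactomorphism.
\end{cor}

Condition (a) holds for a typical lens space in every dimension.

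\begin{cor}[Almost all lens spaces]\label{cor:almost all}
The conclusions of Theorem \ref{thm:main} and Corollary \ref{cor:unbounded} hold for $L(k,q)=L_k^3(1,q)$ whenever $q\not\equiv\pm1\pmod k$. For every $n\geq2$ they hold for all weights $\underline w\in(\Z_k^\times)^n$ outside a proportion at most $C_n/\varphi(k)$, where $\varphi$ is Euler's function and $C_n$ depends only on $n$.
\end{cor}

\begin{rmk}
The theorem does not cover every lens space. In dimension three it leaves out exactly the families $L(k,1)$ and $L(k,k-1)$, and it makes no claim about real projective spaces of any dimension.
\end{rmk}

Theorem \ref{thm:main} comes from a new family of quasimorphisms on the universal cover. Fix a prime $\ell$, and let $\ord_\ell$ be the $\ell$-adic valuation. For $s>0$ put
$$
a_j(s)=s+\ord_\ell w_j,\qquad a(s)=\sum_{j=1}^na_j(s),\qquad
\mathbb T_s=\Big\{[z]\in L\ \Big|\ |z_j|^2=\frac{a_j(s)}{a(s)}\text{ for all }j\Big\}.
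$$
We call $s$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
\sum_{j=1}^n w_j\,a_j(s)\leq k\,(s+\ord_\ell k).
\end{equation}
The admissible values form an interval, possibly empty. It depends on the integers $w_j$, and not only on their classes modulo $k$.

\begin{thm}[$\ell$-adic non-linear Maslov indices]\label{thm:indices}
For every admissible $s$ there is a homogeneous quasimorphism $\mu_s:\tCont(L)\to\R$ of defect at most $C_s$, with $C_s$ locally bounded in $s$, such that:
\begin{enumerate}
\item\label{it:torus} \emph{Superheavy torus}: if $\phi$ is generated by $h_t$ then
$$
\int_0^1\min_{\mathbb T_s}h_t\,dt\leq\frac{\mu_s(\phi)}{a(s)}\leq\int_0^1\max_{\mathbb T_s}h_t\,dt .
$$
\item\label{it:monotone} \emph{Monotonicity}: $\phi\leq\psi$ implies $\mu_s(\phi)\leq\mu_s(\psi)$.
\item\label{it:discriminant} \emph{Relation with discriminant points}: if $\phi=[\{\phi_t\}_{t\in[0,1]}]$ and $\phi_t$ has no discriminant point for $t>0$, then $|\mu_s(\phi)|\leq C_s$.
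\item\label{it:loops} \emph{Loops}: for $\theta\in\pi_1(\Cont_0(L))$ the function $s\mapsto\mu_s(\theta)$ is affine.
\end{enumerate}
\end{thm}

For example, on $L_5^3(1,2)$ with $\ell=2$ every $s\geq1$ is admissible, and $\mathbb T_s$ is the torus $|z_2|^2=(1+1/s)|z_1|^2$. Because the torus moves with $s$, the $\mu_s$ are independent. By (\ref{it:loops}) their second differences in $s$ descend to $\Cont_0(L)$, although we do not compute the fundamental group of $\Cont_0(L)$.

The proofs use generating functions and singular cohomology, and borrow several ideas. Deforming spectral invariants by an $\ell$-adic valuation is due to Sun \cite{Sun}, who used Floer theory to interpolate between two quasimorphisms on $\mathrm{Ham}(\C P^n)$ distinguished by Kawamoto and Shelukhin \cite{KS}. Case (b) rests on a generating function version of their phenomenon. The passage from a maximum formula to a superheavy fibre follows \cite{MSV,Sun}. The auxiliary coordinate behind \eqref{eq:admissible} corresponds to the spurious facets with which Wilson and Woodward \cite{WW} found open sets of non-displaceable tori in toric orbifolds (see also \cite{ABM}). Transferring a contact quasimorphism through a superheavy set is in the spirit of Borman and Zapolsky \cite{BZ}.

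Section \ref{sec:index} introduces an $\ell$-adic cohomological index for circle actions. Section \ref{sec:maslov} uses it to define a non-linear Maslov index for circle-equivariant isotopies of a linear space. In Section \ref{sec:lens} we transfer this index to lens spaces and prove Theorem \ref{thm:indices}. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:applications}.

\section{The $\ell$-adic cohomological index}\label{sec:index}

Let $\mathbb K$ be the field of fractions of the ring of finite sums $\sum c_t\tau^t$ with $c_t\in\mathbb Q$ and $t\in\R$. Give it the valuation $\val(\sum c_t\tau^t)=\min(\ord_\ell c_t+t)$, and let $\cO$ be its valuation ring. Fix $s>0$.

For a pair $(X,Y)$ of $S^1$-spaces let $C^*(X,Y)$ be the \emph{direct sum} of the modules of normalized singular cochains with coefficients in $\cO$. The action is a homotopy from the identity to itself. Let $\iota$ be the transpose of its prism operator. It has degree $-1$, anticommutes with $d$, squares to zero and is a graded derivation of the cup product (cf.\ \cite{Fra}). We define the $\Z_2$-graded module
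$$
\cH(X,Y)=\cH_s(X,Y)=H\big(C^*(X,Y),\,d+\tau^s\iota\big).
$$
Then $\cH(X)$ is a unital $\cO$-algebra and $\cH(\mathrm{point})=\cO$. We use three standard facts.

\emph{Invariance.} A complex of this kind that is acyclic for $d$ is acyclic for $d+\tau^s\iota$, by induction on the top degree of a cocycle. Hence equivariant maps that are isomorphisms on integral homology are isomorphisms on $\cH$, and there are exact sequences of pairs and Mayer--Vietoris sequences.

\emph{Finite models.} If $H_*(X,Y;\Z)$ is finitely generated, the integral chain complex is the sum of a contractible complex and a free complex of finite rank, with generators only in degrees $j$ such that $H_j\neq0$ or $H_{j-1}\neq0$. By the homological perturbation lemma, $(C^*(X,Y),d+\tau^s\iota)$ is then homotopy equivalent to a free $\cO$-module on generators in the same degrees, with differential
\begin{equation}\label{eq:model}
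D_s=d_0+\tau^sd_1+\tau^{2s}d_2+\cdots .
\end{equation}
Here $d_j$ is an integer matrix of degree $1-2j$, independent of $s$. The perturbation series is finite for degree reasons. If $X$ and $Y$ have finitely generated homology, we can apply this to $C^*(X)=C^*(X,Y)\oplus C^*(Y)$, counting the off-diagonal part of $d$ in the perturbation. We get a model $M=M''\oplus M'$ for $X$, in which $M''$ is a subcomplex and a model for $(X,Y)$, and the quotient $M'$ is a model for $Y$. The unit is represented by an integer vector $\mathbf 1$ of degree zero, independent of $s$.

\emph{K\"unneth formula.} For open pairs with finitely generated homology, the cross product identifies the complex of a product of pairs with the tensor product, up to quasi-isomorphism. Over the valuation ring $\cO$ a finite model is a direct sum of complexes $\cO$ and $\cO\xrightarrow{c}\cO$. So $\cH$ of a product is spanned by cross products and torsion elements, and if one factor has a summand $\cO$ then $\cH$ of the other factor is, up to parity, a summand.

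The \emph{index} of an $S^1$-space $A$ is
$$
\ind A=\ind_sA=\inf\{\val c\mid c\in\cO,\ c\cdot1=0\text{ in }\cH(A)\}.
$$
An equivariant map $A\to A'$ gives $\ind A\leq\ind A'$. For invariant open sets $U,U'$ we have
\begin{equation}\label{eq:union}
\begin{aligned}
\ind(U\cup U')&\leq\ind U+\ind U',\\
\ind(U\cup U')&=\max(\ind U,\ind U')\quad\text{if }\cH^{\rm odd}(U\cap U')=0.
\end{aligned}
\end{equation}
Indeed, a multiple of $1$ vanishing on $U$ and on $U'$ comes from $\cH^{\rm odd}(U\cap U')$, and this module is killed by every element of valuation greater than $\min(\ind U,\ind U')$.

By a representation we mean a finite-dimensional unitary representation $E$ of $S^1$ whose weights $u_j$ are all non-zero. We denote its unit sphere by $S(E)$ and put
$$
\dim_sE=\sum_j(s+\ord_\ell u_j).
$$
For a line of weight $u$ we have $\cH(S(E))=\cO/u\tau^s$, in even degree. By the K\"unneth formula, for any $E$ the module $\cH(E,E\smallsetminus0)$ is even and free of rank one, and its image in $\cH(E)=\cO$ is generated by $\tau^{\dim_sE}$. Thus
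\begin{equation}\label{eq:sphere}
\ind S(E)=\dim_sE,\qquad\cH^{\rm odd}(S(E))=0 .
\end{equation}

A \emph{conical function} on $E$ is a continuous invariant function that is positively homogeneous of degree $2$. For such a function we put
$$
A_F=\{F\leq0\}\cap S(E),\qquad \ind F=\inf_{\epsilon>0}\ind\big(\{F<\epsilon\}\cap S(E)\big),\qquad\cH(F)=\cH(E,\{F<0\}).
$$
We call $F$ \emph{regular} if it is $\mathcal C^1$ and has no critical point except the origin. Zero is then a regular value on $S(E)$, so the inclusions between sublevel sets near zero are homotopy equivalences. In this case $\ind F=\ind A_F$, and this number is the valuation of the image of $\cH(F)\to\cH(E)=\cO$. Moreover the isomorphism types of $\cH(F)$ and $\cH(A_F)$ are constant in $\mathcal C^1$-continuous families of regular functions.

\begin{lemma}\label{lem:index}
The index of conical functions has the following properties, where convergence means uniform convergence on the sphere.
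\begin{enumerate}
\item If $F'\leq F$ then $\ind F'\geq\ind F$. If $F_j\leq F$ and $F_j\to F$ then $\ind F_j\to\ind F$. The index is constant near a regular function.
\item $\ind(F\oplus F')=\ind F+\ind F'$.
\item If $E=E'\oplus E''$ then $\ind F|_{E'}\leq\ind F\leq\ind F|_{E'}+\dim_sE''$.
\item If in (iii) both $F$ and $F|_{E'}$ are regular and $\cH(F)$ is torsion free, then $\tau^{\dim_sE''}$ kills the torsion of $\cH(F|_{E'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Point (i) follows from the inclusions between sublevel sets. For (ii), by (i), smoothing and Sard's theorem we may assume that $F$ and $F'$ are regular. The inclusion of $\{F\oplus F'<0\}$ in $(\{F<0\}\times E')\cup(E\times\{F'<0\})$ is a homotopy equivalence, as one sees by shrinking the coordinate on which the function is positive. Torsion classes map to zero in $\cO$. So by the K\"unneth formula the image of $\cH(F\oplus F')$ in $\cO$ is the product of the images of $\cH(F)$ and $\cH(F')$.

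For every $\epsilon>0$, compactness gives $R>0$ such that $F_-\leq F\leq F_+$, where
$$
F_\pm=\big(F|_{E'}\pm\epsilon|\cdot|^2\big)\oplus\big(\pm R|\cdot|^2\big).
$$
Now (iii) follows from (i), (ii) and \eqref{eq:sphere}. In (iv), for small $\epsilon$ the K\"unneth formula identifies both modules $\cH(F_\pm)$ with $\cH(F|_{E'})$. It identifies the composite $\cH(F_-)\to\cH(F)\to\cH(F_+)$ with multiplication by $\tau^{\dim_sE''}$, up to a unit. This composite kills torsion.
\end{proof}

The next lemma controls the dependence on $s$. It says that the slope of $s\mapsto\ind_sA$ is about half the degree in which the index is produced.

\begin{lemma}\label{lem:slope}
Let $B\subset A$ be $S^1$-spaces with finitely generated homology and finite index. Then $\ind_sA$ is continuous in $s$. Suppose moreover that $H_j(A,B;\Z)=0$ for $|j-2d|>C$, and that there are $e\geq0$ and an interval $I$ such that
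$$
\tau^e\,\cH_s^{\rm odd}(B)=0\quad\text{and}\quad\ind_sA>\ind_sB+e+2\qquad\text{for all }s\in I.
$$
Then for $s,s'\in I$ we have
$$
|\ind_{s'}A-\ind_sA-d\,(s'-s)|\leq(C+2)\,|s'-s|+e .
$$
\end{lemma}

\begin{proof}
We may assume $A\neq\emptyset$. Take a model $M=M''\oplus M'$ as in \eqref{eq:model}. Call an odd vector $x=\sum_ix_{2i-1}\in M\otimes\mathbb K$ a primitive if $(\sum_jd_j)x=\mathbf1$, and put
$$
x^{(s)}=\sum_i\tau^{-is}x_{2i-1},\qquad\|x\|_s=\max_i\,(is-\val x_{2i-1}),
$$
where the valuation of a vector is the least valuation of its coordinates. Then $x$ is a primitive if and only if $D_sx^{(s)}=\mathbf1$, and $\tau^cx^{(s)}\in M$ if and only if $c\geq\|x\|_s$. Hence $\ind_sA$ is the infimum of $\|x\|_s$ over the set of primitives, and this set does not depend on $s$. If $N\geq1$ bounds the degrees in $M$, it follows that $\|x\|_s$, $\ind_sA$ and $b(s):=\ind_sB$ are $N$-Lipschitz in $s$.

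Write $x=(x'',x')$. Let $x$ be a primitive for $A$ and $y'$ a primitive for $B$, with $\|x'\|_s,\|y'\|_s\leq c$ and $s\in I$. Then $\tau^c(y'-x')^{(s)}$ is an odd cocycle of $M'$, so it becomes exact after multiplication by $\tau^e$. Lifting to $M$ an element of which it is the differential, we obtain
\begin{equation}\label{eq:lift}
\text{a primitive }y=(y'',y')\text{ for $A$ with }\|y-x\|_s\leq c+e .
\end{equation}
For $j=1,2$ let $g_j(s)$ be the infimum of $\|x\|_s$ over the primitives with $\|x'\|_s\leq b(s)+j$. Choose $y'$ with $\|y'\|_s\leq b(s)+1$. Applying \eqref{eq:lift} with $c=\|x\|_s$ gives
$$
\ind_sA\leq g_1(s)\leq\ind_sA+e .
$$
Applying it with $c=b(s)+2$, and using $c+e<\ind_sA$, gives $g_1(s)=g_2(s)$.

Suppose that $|s'-s|\leq1/(2N)$. A primitive that competes for $g_1(s)$ then competes for $g_2(s')$, and at both parameters $\|x\|=\|x''\|$. The components $x''_{2i-1}$ vanish unless $|i-d|\leq C+2$. Therefore
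$$
g_1(s')\leq g_1(s)+d\,(s'-s)+(C+2)|s'-s| .
$$
Exchanging $s$ and $s'$ gives the opposite bound. By subdivision both bounds hold for all $s,s'\in I$, and the lemma follows.
\end{proof}

\section{The $\ell$-adic non-linear Maslov index}\label{sec:maslov}

Let $V$ be a representation, with coordinates $x_j$ of weights $u_j$. A \emph{conical map} is a symplectomorphism of $V\smallsetminus0$ commuting with $S^1\times\R_{>0}$, extended by $0\mapsto0$. Let $\cG(V)$ be the group of isotopies of conical maps starting at the identity, modulo homotopy with fixed endpoints. Such isotopies are generated through $\dot x=i\nabla H_t(x)$ by conical Hamiltonians that are smooth away from the origin. We write $\phi_H\in\cG(V)$ for the element generated by $H$, and $r_t$ for the one generated by $t\pi|x|^2$.

A \emph{fixed point} of $\phi\in\cG(V)$ will mean a non-zero fixed point of its endpoint. The set of $\epsilon$ for which $r_\epsilon\phi$ has a fixed point is closed and nowhere dense. This is \cite[Lemma 3.2]{AAS}, applied to the quotient of $S(V)$ by a finite subgroup of $S^1$ of order prime to the weights.

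We recall the generating functions of \cite{Giv,The}, in the form used in \cite{All}. A conical map $\Phi$ is \emph{small} if $\Phi-\id$ has Lipschitz constant less than $1$. It then has a conical generating function $f$, which is $\mathcal C^1$ on $V$, smooth away from the origin, and characterized by
$$
\nabla f\big(\tfrac12(x+\Phi x)\big)=i(x-\Phi x).
$$
For a path of small maps with Hamiltonian $K_p$ we have the Hamilton--Jacobi equation $\partial_pf_p(\frac12(x+\Phi_px))=K_p(\Phi_px)$. For a tuple $\sigma=(\Phi_1,\dots,\Phi_N)$ of small maps with $N$ odd, define on $V^N$
$$
F_\sigma(\zeta)=\sum_jf_j(\zeta_j)+2\sum_{j<l}(-1)^{j+l}\omega(\zeta_j,\zeta_l),\qquad\omega(\zeta,\zeta')=\langle i\zeta,\zeta'\rangle .
$$
Writing $\zeta_j=\frac12(\xi_j+\Phi_j\xi_j)$ we find, with indices modulo $N$,
\begin{equation}\label{eq:gradient}
\nabla_jF_\sigma+\nabla_{j+1}F_\sigma=2i(\xi_{j+1}-\Phi_j\xi_j).
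\end{equation}
Since $N$ is odd, the non-zero critical points of $F_\sigma$ correspond to the fixed points $\xi_1$ of $\Phi=\Phi_N\cdots\Phi_1$. The function is smooth near them, and the kernel of its Hessian is isomorphic to $\ker(d\Phi-\id)$. For a family of tuples whose product has Hamiltonian $K_p$, the Hamilton--Jacobi equation gives
\begin{equation}\label{eq:derivative}
\partial_pF_{\sigma_p}=K_p(\xi_1)\quad\text{at critical points.}
\end{equation}

A tuple \emph{represents} $\phi\in\cG(V)$ if it consists of the increments of an isotopy in the class $\phi$ along a subdivision of $[0,1]$, so fine that all increments within each subinterval are small. We allow repeated subdivision points. We define
$$
\m_s(\phi)=\frac{N+1}2\dim_sV-\ind_sF_\sigma .
$$

Let us check that this is well defined. Put $v=\sum_{j\leq N}(-1)^j\zeta_j$. Then
$$
F_{(\sigma,\id,\id)}=F_\sigma-2\omega(\zeta_{N+1}+v,\zeta_{N+2}+v).
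$$
So appending two identities adds, after a linear change of variables, a non-degenerate Hermitian form of index $\dim_sV$. This does not change $\m_s$. After appending identities, any two tuples representing $\phi$ are joined by a path $\sigma_p$ of such tuples. For generic small $\epsilon>0$ all the functions $F_{(\sigma_p,r_{-\epsilon},\id)}$ are regular, so they have the same index. As $\epsilon\to0$ they converge from below to $F_{(\sigma_p,\id,\id)}$, and we conclude by Lemma \ref{lem:index}(i). If $\phi$ has no fixed point, the same argument shows that the isomorphism type of $\cH(F_\sigma)$ depends only on $\phi$.

\begin{prop}\label{prop:maslov}
The map $\m_s:\cG(V)\to\R$ has the following properties:
\begin{enumerate}
\item \emph{Quasimorphism property}: $-\dim_sV\leq\m_s(\phi'\phi)-\m_s(\phi')-\m_s(\phi)\leq0$.
\item \emph{Linear flows}: if $H=\pi\sum t_j|x_j|^2$ then $\m_s(\phi_H)=\sum\lceil t_j\rceil(s+\ord_\ell u_j)$.
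\item \emph{Monotonicity}: if $H_t\leq H'_t$ then $\m_s(\phi_H)\leq\m_s(\phi_{H'})$.
\item \emph{Relation with fixed points}: let $\phi_p$, $p\in[0,1]$, be a smooth path in $\cG(V)$ with Hamiltonian $K_p$. If for every $p$ we have $K_p<0$ at the fixed points of $\phi_p$, then $\m_s(\phi_1)\leq\m_s(\phi_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) If $\sigma$ and $\sigma'$ represent $\phi$ and $\phi'$ then $(\sigma,\sigma',\id)$ represents $\phi'\phi$. On the subspace $\zeta_{N+N'+1}=-v$, whose complement is isomorphic to $V$, its generating function restricts to $F_\sigma\oplus F_{\sigma'}$. Apply Lemma \ref{lem:index}(ii) and (iii).

(ii) By Lemma \ref{lem:index}(ii) we may assume that $V$ is a line. With $N$ equal steps, $F_\sigma$ is a Hermitian form with eigenvalues $\tan(\pi t/N)-\tan(\pi l/N)$, $|l|\leq(N-1)/2$. Exactly $(N+1)/2-\lceil t\rceil$ of them are non-positive.

(iii) The element $\phi_{H'}^{-1}\phi_H$ has a non-positive Hamiltonian, so it is represented by a tuple with all $f_j\leq0$. Thus $\m_s(\phi_{H'}^{-1}\phi_H)\leq\m_s(\id)=0$, and we apply (i).

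(iv) Choose a smooth family of representing tuples, with generating functions $F_p$. By \eqref{eq:derivative}, a partition of unity and averaging, there is an invariant vector field $X_p$ on the sphere with $\partial_pF_p+dF_p(X_p)<0$ on $\{F_p=0\}$. For small $\epsilon$ its flow maps $\{F_0<\epsilon\}$ equivariantly into $\{F_1<\epsilon\}$.
\end{proof}

By (i), $\bm_s(\phi)=\lim_{j\to\infty}\m_s(\phi^j)/j$ is a homogeneous quasimorphism of defect at most $2\dim_sV$, and
\begin{equation}\label{eq:homogenization}
\bm_s\leq\m_s\leq\bm_s+\dim_sV .
\end{equation}
Like every homogeneous quasimorphism, it is invariant by conjugation and additive on commuting elements. It is continuous in $s$, being a locally uniform limit of functions $\m_s(r_{\epsilon_j}\phi^j)/j$, where $\epsilon_j\in(0,1)$ is chosen so that $r_{\epsilon_j}\phi^j$ has no fixed point. These functions are continuous by Lemma \ref{lem:slope}.

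\begin{prop}\label{prop:fibre}
Let $P=(P_1,\dots,P_d):V\smallsetminus0\to\R^d$ be smooth and $(S^1\times\R_{>0})$-invariant, and suppose that $|x|^2,P_1,\dots,P_d$ Poisson commute. For $f\in C^\infty(\R^d)$ put $H_f=\pi|x|^2f(P)$. Then there is a point $p(s)$ in the image of $P$ such that
$$
\bm_s(\phi_{H_f})=\dim_sV\cdot f(p(s))\qquad\text{for all }f.
$$
\end{prop}

\begin{proof}
The flows of the $H_f$ commute, so the left hand side is additive and monotone in $f$. It is therefore the integral of $f$ against a positive measure on the image of $P$, of mass $\dim_sV$. Suppose that this measure is not concentrated at a point. Then there are $f,f'\geq0$ with disjoint supports, both of integral $1$.

Fix a large $R$. For $(t,t')\in[0,R]^2$ represent the flow of $-H_{\epsilon+tf+t'f'}$ by $N$ equal steps, with generating function $F_{t,t'}$. This function is non-increasing in $t$ and $t'$. Choose $\epsilon\in(0,1)$ so that $F_{R,0}$ and $F_{0,R}$ are regular, and then $\delta\in(0,1)$ so that $F_{t,t'}$ is regular for $t,t'\leq2\delta$. For a decreasing diffeomorphism $\gamma$ of $[0,R]$ put
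$$
\mathcal A_\gamma=\{(t,\zeta)\in[0,R]\times S(V^N)\mid F_{t,\gamma(t)}(\zeta)\leq0\}.
$$
Consider a critical point of $F_{t,\gamma(t)}$, with associated fixed point $\xi$. By \eqref{eq:derivative} the $t$-derivative there is $-H_f(\xi)-\gamma'(t)H_{f'}(\xi)$. Exactly one of the two terms is non-zero: the supports are disjoint, and on the common zero set of $H_f$ and $H_{f'}$ the map is $r_{-\epsilon}$. So zero is a regular value of the function defining $\mathcal A_\gamma$, and of its restriction to the boundary. Hence $\ind\mathcal A_\gamma$ is locally constant in $\gamma$. It is constant, because the set of all $\gamma$ is convex.

If $\gamma$ fixes $3R/4$ then $\ind\mathcal A_\gamma\geq\ind F_{3R/4,3R/4}$. If $\gamma$ fixes $\delta$, cover $\mathcal A_\gamma$ by the sets $\{t<\delta+\eta\}$ and $\{t>\delta-\eta\}$ with $\eta$ small. They map equivariantly to $A_{F_{2\delta,R}}$ and $A_{F_{R,2\delta}}$. Their intersection has the same cohomology $\cH$ as $A_{F_{\delta,\delta}}$, hence as $A_{F_{0,0}}$. The latter retracts to the sphere of a representation, so the odd part vanishes. By \eqref{eq:union} we obtain
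$$
\ind F_{3R/4,3R/4}\leq\max(\ind F_{2\delta,R},\ind F_{R,2\delta}).
$$
With \eqref{eq:homogenization} this gives $3R/2\leq R+2\delta+\dim_sV$, which is false for large $R$.
\end{proof}

\begin{cor}\label{cor:torus}
Let $T_s=\{x\in V\mid\pi|x_j|^2=s+\ord_\ell u_j\text{ for all }j\}$. For every conical Hamiltonian,
$$
\int_0^1\min_{T_s}H_t\,dt\leq\bm_s(\phi_H)\leq\int_0^1\max_{T_s}H_t\,dt .
$$
In particular $\bm_s$ vanishes on isotopies that fix $T_s$ pointwise.
\end{cor}

\begin{proof}
Take $P_j=|x_j|^2/|x|^2$. Proposition \ref{prop:maslov}(ii) shows that $p(s)=P(T_s)$. Let $c(t)$ be smooth with $c(t)\dim_sV<\min_{T_s}H_t$. By compactness there is $f\geq0$ with $f(p(s))=0$ and $H_t\geq c(t)\pi|x|^2-H_f$. Monotonicity gives $\bm_s(\phi_H)\geq\dim_sV\int_0^1c$, hence the lower bound. The upper bound is proved in the same way. Finally, a conical Hamiltonian vanishes wherever its vector field does.
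\end{proof}

The last result of this section will be applied to loops. It requires a uniform bound on torsion.

\begin{lemma}\label{lem:torsion}
If $\sigma$ represents an element $\phi$ without fixed points, then $\tau^{\dim_sV}$ kills $\cH^{\rm odd}(A_{F_\sigma})$.
\end{lemma}

\begin{proof}
This module is torsion, because the index is finite, and it injects into $\cH(F_\sigma)$ by the exact sequence of the pair. Choose $\epsilon\in(0,1)$ so that $r_\epsilon\phi^{-1}$ has no fixed point, and represent this element by $\sigma'$. Then $(\sigma,\sigma',\id)$ represents $r_\epsilon$, so $\cH(F_{(\sigma,\sigma',\id)})\cong\cO$. By Lemma \ref{lem:index}(iv), $\tau^{\dim_sV}$ kills the torsion of $\cH(F_\sigma\oplus F_{\sigma'})$. Since $\cH(F_{\sigma'})$ has a non-zero map to $\cO$, it has a summand $\cO$. So $\cH(F_\sigma)$ is a summand of $\cH(F_\sigma\oplus F_{\sigma'})$.
\end{proof}

\begin{prop}\label{prop:affine}
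Let $I\subset(0,\infty)$ be a compact interval. If the endpoint of $\phi\in\cG(V)$ is the identity near $\bigcup_{s\in I}T_s$, then $s\mapsto\bm_s(\phi)$ is affine on $I$.
\end{prop}

\begin{proof}
The endpoint $\Phi$ is the identity on a connected open cone $U\subset V\smallsetminus0$ that contains these tori and is invariant by the diagonal unitary matrices. We show that $\bm_s(\phi)$ differs from an affine function by at most a constant depending only on $I$ and $U$. Applying this to $\phi^j$ and dividing by $j$ then proves the proposition.

Let $e=\max_I\dim_sV$. Choose a conical Hamiltonian $K\geq0$ that depends only on the $|x_j|$, vanishes outside $U$ and exceeds $2e+2$ on every $T_s$, $s\in I$. Choose an even $N'$ such that, for all $\epsilon,p\in[0,1]$, the flow $\psi_p=r_\epsilon\phi_{pK}$ can be cut into $N'$ equal small steps. These choices do not depend on $\phi$.

Now let $\sigma$ be a tuple of length $N$ representing $\phi$, and choose $\epsilon\in(0,1)$ so that $\psi_0\phi$ and $\psi_1\phi$ have no fixed point. Let $F_p$ be the generating function of $\sigma$ followed by the $N'$ steps of $\psi_p$. It is non-decreasing in $p$, so $B=A_{F_1}$ is contained in $A=A_{F_0}$. Proposition \ref{prop:maslov}(i), \eqref{eq:homogenization} and Corollary \ref{cor:torus} give
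$$
\ind_sA-\ind_sB=\m_s(\phi_K\psi_0\phi)-\m_s(\psi_0\phi)\geq\bm_s(\phi_K)-e>e+2 .
$$
By Lemma \ref{lem:torsion}, $\tau^e$ kills $\cH_s^{\rm odd}(B)$. To apply Lemma \ref{lem:slope} it remains to locate $H_*(A,B;\Z)$.

Each $\xi\in U$ gives a critical point of $F_\sigma$, of nullity $\dim_\R V$. Since the nullity is constant and $U$ is connected, the Morse index is constant too. Call it $2d$. Let $\xi$ be a fixed point of some $\psi_p\phi$. If $K(\xi)=0$ then $\psi_p^{-1}\xi=\psi_0^{-1}\xi$, so $\xi$ is a fixed point of $\psi_0\phi$, which is excluded. Hence $\xi\in U$, and the first $N$ coordinates of the associated critical point of $F_p$ form the critical point of $F_\sigma$ associated to $\xi$. In these coordinates $F_p$ and $F_\sigma$ differ by an affine function. So the Hessian of $F_p$ restricts to that of $F_\sigma$ on a subspace of codimension $N'\dim_\R V$. Its index, and the sum of its index and nullity, therefore lie in
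$$
[2d,\,2d+C],\qquad C=(N'+1)\dim_\R V .
$$
The same holds on the sphere, since the radial direction is in the kernel.

On the sphere replace $F_p$ by $F_p+\eta p$, with $\eta>0$ small. This does not change the homotopy type of $(A,B)$. By compactness and semicontinuity, the bounds on the Hessians persist at all critical points of value zero. The equation $F_p(\zeta)+\eta p=0$ now defines a $\mathcal C^1$ function $p(\zeta)$ on the region between $\partial A$ and $\partial B$. It is smooth near its critical points, which are interior, and there the Hessian of $-p$ is a positive multiple of that of $F_p$. Perturbing $-p$ to a Morse function, we see that $A$ is obtained from $B$ by attaching cells of dimensions in $[2d,2d+C]$.

By Lemma \ref{lem:slope}, $\ind_sA$ differs from an affine function on $I$ by at most $(C+2)|I|+e$. The same is then true of $\m_s(r_\epsilon\phi)$, which differs from $\bm_s(\phi)$ by at most $2e$.
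\end{proof}

\section{Quasimorphisms on lens spaces}\label{sec:lens}

In this section we prove Theorem \ref{thm:indices}. Let $V=\C^n\times\C$, with coordinates $(z,y)$ and weights $(w_1,\dots,w_n,-k)$. We write $O(1)$ for any quantity bounded by a universal multiple of $\dim_sV$. Every element of $\cG(V)$ preserves
$$
J=k|y|^2-\sum_jw_j|z_j|^2 ,
$$
since $J$ is a multiple of the moment map. Where $y=|y|e^{i\vartheta}\neq0$ put $Z_j=e^{iw_j\vartheta/k}z_j$. The vector $Z$ is well defined modulo $G$, and its class is $S^1$-invariant. In the local coordinates $(Z,\vartheta,J)$ the radial Liouville form of $V$ is the sum of that of $\C^n$ and $\frac J{2k}\,d\vartheta$.

A contact isotopy $\{\phi_t\}$ of $L$ starting at the identity, with Hamiltonian $h_t$, lifts to a homogeneous $G$-equivariant isotopy $\{\Phi_t\}$ of $\C^n\smallsetminus0$, with Hamiltonian $H_t(Z)=\pi|Z|^2h_t([Z/|Z|])$. We can regard $H_t(Z)$ as an $S^1$-invariant function on $\{z\neq0,\,y\neq0\}\subset V$. Its local flow is
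$$
\widehat\phi_t(Z,\vartheta,J)=(\Phi_t(Z),\vartheta,J).
$$
Since $k|y|^2=J+\sum w_j|Z_j|^2$, this flow is defined for all $t$ on $\Omega=\{J\geq0,\,z\neq0\}$. \emph{Condition \eqref{eq:admissible} says exactly that $T_s\subset\Omega$.}

Let $s$ be admissible. An element of $\cG(V)$ is an \emph{extension} of $\phi\in\tCont(L)$ if it is represented by an isotopy that agrees on $T_s$ with $\{\widehat\phi_t\}$, for some representative $\{\phi_t\}$ of $\phi$. To construct one, put $\rho=J/|z|^2$ and take the flow of the conical Hamiltonian
\begin{equation}\label{eq:cutoff}
\chi(\rho)\,H_t(Z).
\end{equation}
Here $\chi:\R\to[0,1]$ is supported in $[-\frac34,2R]$ and equals $1$ on $[-\frac12,R]$. It is independent of $R$ on the negative axis and satisfies $|\chi'|\leq2/R$ on the positive axis. Note that $\rho>-1$ implies $y\neq0$. For large $R$ this flow agrees with $\{\widehat\phi_t\}$ near any given compact subset of $\Omega$.

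If $\Psi$ and $\Psi'$ are extensions of $\phi$, then $\Psi^{-1}\Psi'$ is represented by an isotopy that fixes $T_s$ pointwise. This is clear if they come from the same representative. In general we apply \eqref{eq:cutoff} to a homotopy between the two representatives: the resulting path of endpoints is constant on $T_s$. By Corollary \ref{cor:torus} we get $\bm_s(\Psi')=\bm_s(\Psi)+O(1)$. Moreover, for large $R$ the product of the extensions \eqref{eq:cutoff} of two elements is an extension of their product. So any choice of extensions gives a quasimorphism $\phi\mapsto\bm_s(\Psi)$ of defect $O(1)$. We define $\mu_s$ to be its homogenization. It has defect $O(1)$, and
\begin{equation}\label{eq:extension}
\mu_s(\phi)=\bm_s(\Psi)+O(1)\qquad\text{for every extension $\Psi$ of $\phi$.}
\end{equation}

\subsection*{Superheavy torus}
For large $R$ the values of \eqref{eq:cutoff} on $T_s$ are those of $a(s)h_t$ on $\mathbb T_s$. By Corollary \ref{cor:torus} and \eqref{eq:extension}, the required bounds for $\mu_s(\phi)$ hold up to $O(1)$. The error disappears on applying them to the $j$-fold concatenation of the isotopy and dividing by $j$.

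\subsection*{Monotonicity}
If $\phi\leq\psi$ then $\phi^{-j}\psi^j\geq\id$ for $j>0$. By the previous property $\mu_s(\phi^{-j}\psi^j)\geq0$. Hence $j\mu_s(\psi)\geq j\mu_s(\phi)+O(1)$, and we let $j\to\infty$.

\subsection*{Relation with discriminant points}
The assumption means that $\Phi_t(Z)\notin GZ$ for $Z\neq0$ and $t>0$. The cut-off in \eqref{eq:cutoff} may create fixed points near $z=0$ and in $\{J<0\}$. We remove the former by a rotation, and dominate the latter by a flow supported in $\{J\leq0\}$.

Fix $t_0\in(0,1)$ with $t_0\max|h|\leq1$, and let $\Psi_t$ be the flow of \eqref{eq:cutoff}. Since $\rho\chi'(\rho)$ is bounded independently of $R$, this flow changes $|z|^2$ by a factor between $1/\Gamma$ and $\Gamma$, for some $\Gamma\geq1$ independent of $R$. Let $\kappa\in\cG(V)$ be given by the action of the arc from $1$ to $e^{i\pi/k}$ in $S^1$. It fixes $Z$ and $J$, and subtracts $\pi$ from $\vartheta$. Let
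$$
K=|z|^2\beta(\rho),
$$
where $\beta$ is smooth and convex, vanishes for $\rho\geq0$ and equals $-\rho-\delta$ for $\rho\leq-2\delta$. Then $K$ vanishes on $T_s$. Since $|\beta-\rho\beta'|\leq\delta$, the flow of $K$ rotates $Z$ with angular speed at most $2\delta$. Consider the path
$$
\Xi_t=\phi_{-S(t-t_0)K}\,\Psi_t\,\kappa,\qquad t\in[t_0,1].
$$
We fix $S>4\pi\Gamma\max|h|$, then take $R$ large and $\delta\leq1/(4\Gamma)$ small.

A point with $-1/(2\Gamma)\leq\rho\leq R/\Gamma$ stays in $\{\chi=1\}$ under the flow $\Psi_t$. So $\Xi_t$ sends its coordinate $Z$ to $e^{i\eta}\Phi_t(Z)$ with $|\eta|\leq2\delta S$. For small $\delta$ this is not in $GZ$, by compactness, and the point is not fixed. At a point with $\rho>R/\Gamma$, or with $z=0$, the flow of $K$ is stationary and $|\dot\vartheta|\leq4\pi k\max|h|/R$ along $\Psi_t$. For large $R$ the total change of $\vartheta$ is close to $-\pi$, and again the point is not fixed.

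Thus the fixed points of $\Xi_t$ satisfy $\rho<-1/(2\Gamma)$. There $K\geq|z|^2/(4\Gamma)$, so the Hamiltonian of the path, which is at most $-SK+\pi|z|^2\max|h|$, is negative. Proposition \ref{prop:maslov}(iv) gives $\m_s(\Xi_1)\leq\m_s(\Xi_{t_0})$. By Corollary \ref{cor:torus}, $\bm_s$ vanishes on the flow of $K$ and $\bm_s(\Psi_{t_0})=O(1)$. Hence $\bm_s(\Psi_1)\leq O(1)$. Replacing $S$ by $-S$ and reversing the path gives the lower bound. By \eqref{eq:extension} we conclude that $\mu_s(\phi)=O(1)$.

\subsection*{Loops}
Let $\theta$ be a loop and $I$ a compact interval of admissible values. Replacing $\theta$ by $\theta^k$, we may assume that its lift to $\C^n$ is a loop. For large $R$, the extension $\Psi$ given by \eqref{eq:cutoff} has endpoint equal to the identity near $\bigcup_{s\in I}T_s$. Then $\Psi^j$ is an extension of $\theta^j$ for all $j\geq1$ and $s\in I$. By \eqref{eq:extension} it follows that $\mu_s(\theta)=\bm_s(\Psi)$, which is affine on $I$ by Proposition \ref{prop:affine}.

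This completes the proof of Theorem \ref{thm:indices}.

\section{Unboundedness of the group of contactomorphisms}\label{sec:applications}

For equal weights the tori $\mathbb T_s$ all coincide, so we first need another way to tell the $\mu_s$ apart. Take $\underline w=(1,\dots,1)$ and $\ell=2$. Let $V_0=\C^n$ with all weights equal to $1$, and denote its indices by $\m_s^0$ and $\bm_s^0$. A Reeb invariant Hamiltonian $h$ on $L$ generates an element $\phi_h\in\tCont(L)$, and its lift $H$ generates an element $\phi_H\in\cG(V_0)$.

\begin{lemma}\label{lem:strict}
For admissible $s$ and Reeb invariant $h$ we have $\mu_s(\phi_h)=\bm_s^0(\phi_H)$.
\end{lemma}

\begin{proof}
Here $H(Z)=H(z)$, so no cut-off is needed near $y=0$. Let $\chi_0$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For large $R$ the Hamiltonian $\chi_0(\rho/R)H(z)$ generates an extension $\Psi^R$ of $\phi_h$. Its second derivatives are bounded independently of $R$, and its gradient converges to that of $H(z)$ uniformly on the sphere. So a single subdivision works for all $R$, and the generating functions of $r_{-\epsilon}\Psi^R$ converge uniformly on the sphere. The limit is the direct sum of generating functions of $r_{-\epsilon}\phi_H$ on $V_0$ and of $r_{-\epsilon}$ on $\C$. For generic $\epsilon\in(0,1)$ it is regular. Lemma \ref{lem:index} and Proposition \ref{prop:maslov}(ii) then give $\m_s(r_{-\epsilon}\Psi^R)=\m^0_s(r_{-\epsilon}\phi_H)$ for large $R$. So the two sides of the lemma differ by $O(1)$, and by homogeneity they are equal.
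\end{proof}

Let $Q(z)=\sum z_j^2$ and
$$
P=1-\frac{|Q(z)|^2}{|z|^4}=\frac{4\,|\mathrm{Re}\,z\wedge\mathrm{Im}\,z|^2}{|z|^4}\in[0,1].
$$
Proposition \ref{prop:fibre} gives $p(s)\in[0,1]$ with $\bm^0_s(\phi_{H_f})=ns\,f(p(s))$ for all $f$. Taking for $f$ the identity shows that $p$ is continuous.

\begin{lemma}\label{lem:quadric}
Let $n\geq3$ and $s_0=2/(n-2)$. Then $p(s_0)=0$, and $p(s)>0$ for $s>s_0$.
\end{lemma}

\begin{proof}
The value $s_0$ is admissible for $k=2$. By Lemma \ref{lem:strict} we can therefore compute $p(s_0)$ with the quasimorphism $\mu_{s_0}$ of $\R P^{2n-1}$. The flow of $|\mathrm{Im}\,z|^2$ is conjugate to its square in $\tCont(\R P^{2n-1})$, by a linear symplectic map that rescales the real and imaginary parts. So $\mu_{s_0}$ vanishes on it. Since $|z|^2P\leq4|\mathrm{Im}\,z|^2$, monotonicity gives $p(s_0)=0$.

For the second statement put $\varrho=\sqrt P$. Where $\varrho>0$, the flow of $\pi|z|^2\varrho$ rotates the real plane spanned by $\mathrm{Re}\,z$ and $\mathrm{Im}\,z$ with period $1$. On the complexified plane it has eigenvalues $e^{\pm2\pi it}$, and $z$ has a non-zero component in both eigenlines unless $Q(z)=0$. Let $g$ be smooth on $[0,1]$ and constant near $0$. The time-one map of $\pi|z|^2g(\varrho)$ multiplies the two components by $e^{2\pi i(g-\varrho g'\pm g')}$. Hence at a fixed point with $Q(z)\neq0$ we have
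\begin{equation}\label{eq:half}
2(g-\varrho g')\in\Z .
\end{equation}
This also holds where $\varrho=0$, since there the flow is a Reeb rotation.

Let $b$ be smooth and concave, equal to $1-\delta$ near $0$ and to $1-\varrho$ on $[2\delta,1]$. Then $1-\delta\leq b-\varrho b'\leq1$. Let $\psi_t\in\cG(V_0)$ be generated by $t\pi|z|^2b(\varrho)$. It fixes the quadric $\{Q=0\}$ pointwise. For small $t_0>0$, $\psi_{t_0}$ is represented by a single small map, whose generating function $F$ vanishes on the quadric. The complement of the quadric in the sphere maps equivariantly by $Q/|Q|$ to a circle of weight $2$, which has index $s+1$. By \eqref{eq:union} and \eqref{eq:sphere} we get $ns\leq\ind F+s+1$, that is,
$$
\m^0_s(\psi_{t_0})\leq s+1 .
$$
Let $0<\epsilon<t_0(1-\delta)$ and $t\in[t_0,\frac12]$. Then $r_{-\epsilon}\psi_t$ has no fixed point on the quadric, and none elsewhere by \eqref{eq:half}. Its index is therefore independent of $t$, and
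$$
ns\Big(\tfrac12\,b\big(\sqrt{p(s)}\big)-\epsilon\Big)=\bm^0_s(r_{-\epsilon}\psi_{1/2})\leq\m^0_s(r_{-\epsilon}\psi_{t_0})\leq s+1 .
$$
Letting $\epsilon$ and then $\delta$ tend to zero gives $1-\sqrt{p(s)}\leq2(s+1)/(ns)$. The right hand side is less than $1$ for $s>s_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In both cases we find an interval $I=[s_0,s_1]$, quasimorphisms $\mu_s$ on $\tCont(L)$ for $s\in I$ with the properties of Theorem \ref{thm:indices}, a smooth Reeb invariant function $P$ on $L$, and a continuous function $p$ on $I$, such that
\begin{equation}\label{eq:evaluation}
p(s_0)\neq p(s_1),\qquad\mu_s(\phi_{f\circ P})=a(s)\,f(p(s))\quad\text{for all }f\in C^\infty(\R).
\end{equation}

In case (b) we may take $\underline w=(1,\dots,1)$. Let $\ell=2$ and $s_0=2/(n-2)$. Condition \eqref{eq:admissible} reads $ns\leq k(s+\ord_2k)$. It holds for all $s$ if $k\geq n$, and it holds strictly at $s_0$ if $k\geq4$ is even. So we can take $s_1$ slightly larger than $s_0$, and \eqref{eq:evaluation} follows from Lemmas \ref{lem:strict} and \ref{lem:quadric}.

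In case (a) let $g\in G$ be non-scalar of age less than $1$, and let $k'$ be its order. Its diagonal entries are $e^{2\pi iw'_j/k'}$, where the $w'_j$ are positive, prime to $k'$, not all equal, and satisfy $\sum w'_j<k'$. Choose a prime $\ell$ for which the numbers $\ord_\ell w'_j$ are not all equal. Every large $s$ is admissible for $L'=L_{k'}^{2n-1}(\underline w')$. We pull back the quasimorphisms of $L'$ by lifting isotopies along the covering $L'\to L$, and we define $a_j(s)$ using $\underline w'$. The four properties are preserved. For the last one, note that a power of any loop lifts to a loop. Let $j$ maximize $\ord_\ell w'_j$ and put $P=|z_j|^2$. Then $p(s)=a_j(s)/a(s)$ is strictly decreasing, and \eqref{eq:evaluation} follows from Theorem \ref{thm:indices}(\ref{it:torus}) for any admissible $s_0<s_1$.

After composing $P$ and $p$ with an affine function we may assume that $p(s_0)=0$ and $p(s_1)=1$. For $\lambda\in(0,1)$ choose $s\in I$ with $p(s)=\lambda$, and put
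$$
q_\lambda=\frac1{a(s)}\Big(\mu_s-\frac{s_1-s}{s_1-s_0}\,\mu_{s_0}-\frac{s-s_0}{s_1-s_0}\,\mu_{s_1}\Big).
$$
These are homogeneous quasimorphisms with uniformly bounded defect. By Theorem \ref{thm:indices}(\ref{it:loops}) they vanish on the central subgroup $\pi_1(\Cont_0(L))$, so they descend to $\Cont_0(L)$. For $f\in C_c^\infty(0,1)$ let $\Theta(f)$ be the time-one map of $f\circ P$. Since $P$ is Reeb invariant these flows commute, and $\Theta$ is a homomorphism. Formula \eqref{eq:evaluation} gives $q_\lambda(\Theta(f))=f(\lambda)$.

It remains to bound $|\mu_s|$ by the four norms, uniformly for $s\in I$. For $\nu_{\rm SH}$ this is Theorem \ref{thm:indices}(\ref{it:torus}). For $\nu_{\rm FPR}$ it follows from monotonicity and $\mu_s(r_t)=a(s)t$. By Theorem \ref{thm:indices}(\ref{it:discriminant}), a product of $N$ embedded isotopies has $|\mu_s|\leq2C_sN$, which settles $\nu_{\rm dis}$. Finally, deleting the non-positive factors of a factorization can only increase the product in the order $\leq$. So $\mu_s\leq2C_sN_+$, and likewise $\mu_s\geq-2C_sN_-$, which settles $\nu_{\rm osc}$.
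\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unbounded}]
Each of the four norms satisfies $\nu(\Theta(f)^j)\geq|j|\max|f|/C$. Theorem \ref{thm:main}(iv) gives $\nu_{\rm SH}(\Theta(f))\leq\max|f|$ and $\nu_{\rm FPR}(\Theta(f))\leq\max|f|/T+1$. A homogeneous quasimorphism is bounded on commutators, so $\Cont_0(L)$ is not uniformly perfect. The spectral pseudonorm induces a bounded norm on $\Cont_0(L)$ \cite[Proposition 5.3]{AAS}, whereas $\nu_{\rm osc}$ does not. Finally, monotonicity gives $c_-\leq\mu_s/a(s)\leq c_+$. Since $a$ is affine, $q_\lambda$ is the difference between $\mu_s/a(s)$ and a convex combination of $\mu_{s_0}/a(s_0)$ and $\mu_{s_1}/a(s_1)$. Thus $c_+-c_-\geq\max|f|$ on every lift of $\Theta(f)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:almost all}]
If $1<q<k-1$, the generator of $G$ for $L_k^3(1,q)$ is non-scalar and has age $(1+q)/k<1$.

For general $n$, condition (a) holds if the subgroup of $\R^n/\Z^n$ generated by $\underline w/k$ meets the open set $W=\{t_j>0,\ \sum t_j<1,\ t_1\neq t_2\}$. Fix a real trigonometric polynomial that has positive mean and is negative outside $W$. If the subgroup misses $W$, the average of the polynomial over it differs from the mean. So one of the finitely many non-zero frequencies $m\in\Z^n$ of the polynomial satisfies $\sum m_jw_j\equiv0\pmod k$. If $m_j\neq0$, this congruence has at most $|m_j|\,\varphi(k)^{n-1}$ solutions in $(\Z_k^\times)^n$.
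\end{proof}

\end{document}
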